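\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\vol}{\widehat{\operatorname{vol}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Linear independence of points on the modular curves $X_1(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, for an absolute constant $c>0$ and every large prime $p$, any set of at most $p^c$ non-cuspidal complex points of $X_1(p)$ is linearly independent in the Jacobian. Algebraic points are even almost orthogonal for the N\'eron--Tate pairing, whatever their heights and degrees. We deduce an optimal uniform Mordell--Lang bound in small rank for these curves and their small symmetric powers.
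\end{abstract}
\maketitle

\section{Introduction}
Let $p$ be a prime. The non-cuspidal points of the modular curve $X_1(p)$ are the pairs $(E,R)$, where $E$ is an elliptic curve and $R\in E$ has order $p$. We map $X_1(p)$ to its Jacobian $J_1(p)$ using a cusp as base point. Equations for modular curves, such as those computed by Box \cite{box}, are largely wanted for finding points of low degree, and this is done by locating the points in the Jacobian. A basic question is therefore which linear relations can hold there. The cusps are torsion, by the Manin--Drinfeld theorem. We show that there are no other short relations.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, for all sufficiently large primes $p$, any $n\leq p^c$ distinct non-cuspidal points of $X_1(p)(\CC)$ are linearly independent in $J_1(p)(\CC)\otimes\Q$.
\end{theorem}

Thus a modular form on $\Gamma_1(p)$, of any weight, has either no zeros in the upper half-plane or more than $p^c$ inequivalent ones. Likewise, a subgroup of $J_1(p)(\CC)$ of rank $r\leq p^c-1$ contains at most $r$ non-cuspidal points of the curve. These and other consequences are in Section \ref{applications}. Theorem \ref{main} follows from an asymptotic formula for the N\'eron--Tate height $|\cdot|^2$.

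\begin{theorem}\label{orth}
Let $p$ be a large prime, and let $x_1,\ldots,x_n\in X_1(p)(\Qb)$ be distinct non-cuspidal points, with $2\leq n\leq p^{1/100000}$. Then $|x_i|^2\asymp h(j(x_i))+\log p$, and for all $c_1,\ldots,c_n\in\R$,
\[
\Big|\sum_i c_ix_i\Big|^2=\Big(1+O\Big(\frac{\log n}{\log p}\Big)\Big)\sum_i c_i^2|x_i|^2 .
\]
The implied constants are absolute.
\end{theorem}

Several weaker kinds of independence were known. The case $n=1$ is the explicit Manin--Mumford problem, solved for $X_0(p)$ by Baker \cite{baker} and Tamagawa \cite{tamagawa}. Michel and Ullmo \cite{mu} studied points of small height on $X_0(N)$. Abramovich's gonality bound \cite{abramovich} excludes relations with small coefficients, whereas ours are arbitrary. Buium and Poonen \cite{bp} treat special points mapped to a fixed elliptic curve. For general curves, the uniform Mordell--Lang theorem of Dimitrov--Gao--Habegger \cite{dgh} and K\"uhne \cite{kuhne}, made explicit by Yu, Yuan and Zhou \cite{yyz}, bounds the number of points in a group of rank $r$ by $C(g)^{1+r}$. The recently announced proof of Vojta's conjecture (see \cite[\S1.4]{turcas}) concerns points of bounded degree, and we do not use it.

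The proof estimates the pairing of two points. Section \ref{heights} gives the upper bound, a uniform version of Mumford's inequality \cite{mumford}. A lower bound amounts to showing that two points cannot be congruent modulo a large ideal. In Section \ref{determinant} we prove this with a determinant of modular units, in the spirit of Masser--W\"ustholz \cite{mw} and Laurent \cite{laurent}. Isogenous points do satisfy congruences, and Section \ref{isogenous} controls these by an entropy inequality. For points of very different heights, Section \ref{vojta} uses Vojta's method \cite{vojta}, through arithmetic volumes as in \cite{yyz}. That method normally needs both heights to be large. We remove this condition by exploiting the diamond operators, an idea modelled on Bombieri's equivariant Thue--Siegel principle \cite{bombieri}.

The method has limits. It needs the diamond operators, so it says nothing about $X_0(p)$ or $X_{\mathrm{ns}}^+(p)$, and it does not answer Serre's uniformity question. The exponent $c$ is very small. In particular, $p^c$ is far below the rank of $J_1(p)(\Q)$, so the theorem does not by itself determine the points over a given number field.

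\section{Heights on $X_1(p)$}\label{heights}
\subsection{Notation}
Throughout, $p$ is large and implied constants are absolute. Write $X=X_1(p)$, $Y=Y_1(p)$ and $J=J_1(p)$. The genus $g$ of $X$ and $N:=\deg j$ are both $\asymp p^2$. There are $p-1$ cusps, of width $1$ or $p$.

Put $\xi:=j^*\mathcal{O}(1)/N$. We identify a divisor $D$ with the class of $D-(\deg D)\xi$ in $J(\Qb)\otimes\R$, so that cusps and fibres of $j$ have class zero. The N\'eron--Tate pairing $\ip{\cdot}{\cdot}$ is normalised as minus the arithmetic intersection pairing. For $x\in X(\Qb)$, let $h(x)$ be the Weil height of $j(x)$, and put
\[
h_\xi(x):=h(x)/N,\qquad H(x):=h(x)+\log p .
\]
If $x=(E,R)$, the stable Faltings height satisfies $h(x)/13-O(1)\leq h_F(E)\leq h(x)/12+O(1)$. An isogeny of degree $n$ changes $h$ by $O(1+\log n)$; see \cite{pazuki}.

A sum $\sum_v$ runs over the places of a sufficiently large number field $F$, with weights $[F_v:\Q_v]/[F:\Q]$. Absolute values extend the usual ones on $\Q$.

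\subsection{Green functions}
Let $\overline\xi$ be $\xi$ with the pull-back of the Weil metric. It is nef, satisfies $\overline\xi^2=0$, and has height function $h_\xi$. Its curvature $\mu_v$ is a probability measure, supported above the unit circle or the Gauss point. Let $g_v$ be the symmetric Green function with $dd^cg_v(x,\cdot)=\mu_v-\delta_x$ and $\int g_v(x,\cdot)\,d\mu_v=0$. The Faltings--Hriljac formula (see \cite{zhang}) gives
\begin{align}
\ip xy&=h_\xi(x)+h_\xi(y)-\sum_v g_v(x,y)\qquad(x\neq y),\label{pairing}\\
|x|^2&=2h_\xi(x)+\widehat{\deg}\,\Omega_x .\label{adjunction}
\end{align}
Here the cotangent line $\Omega_x$ is normed by $\log\|dt\|_v=\lim_{y\to x}(g_v(x,y)+\log|t(y)|_v)$, for a local parameter $t$ at $x$.

The normalisation of the $j$-line in $X$ is smooth away from $p$. Over $\Z_p[\zeta_p]$ its special fibre consists of two Igusa curves, crossing with bounded thickness at $\asymp p$ supersingular points \cite[Chapter 13]{km}. So the skeleton at a finite place $v$ is either a point, or two vertices joined by $\asymp p$ edges of length $\asymp(\log p)/p$, and $\mu_v$ sits on the vertices. The complement of the skeleton is a union of open unit discs, which we call \emph{residue discs}. Put $i_v(x,y):=-\log|t(x)-t(y)|_v$ if $x,y$ lie in a residue disc with coordinate $t$, and $i_v(x,y):=0$ otherwise. Then $g_v=i_v$ for $v\nmid p$. For $v\mid p$, the resistance between the two vertices is $\asymp(\log p)/p^2$, so
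\begin{equation}\label{atp}
-O\Big(\frac{\log p}{p^2}\Big)\leq g_v-i_v\leq O\Big(\frac{\log p}{p}\Big).
\end{equation}

At a cusp of width $w$ we use the parameter $s=q^{1/w}$. Let $x\in Y(\Qb)$. For finite $v$, put $b_v(x):=-\log|s(x)|_v$ if $x$ lies in the residue disc of a cusp, and $b_v(x):=0$ otherwise. For $v\mid\infty$, let $b_v(x)$ be the largest value of $-\log|s|=2\pi\operatorname{Im}(\tau)/w$, over all cusps and all lifts $\tau$ of $x$. Finally, put $e_v:=b_v$ for finite $v$, and $e_v:=b_v+(1+\log^+|j|_v)/N$ for $v\mid\infty$.

\begin{lemma}\label{green}
\begin{itemize}
\item[(a)] There are $\gamma_v\geq0$ with $g_v\geq-\gamma_v$ and $\sum_v\gamma_v\ll(\log p)/g$. Hence
\begin{equation}\label{mumford}
\ip xy\leq h_\xi(x)+h_\xi(y)+O((\log p)/g)\qquad\text{for all }x\neq y\text{ in }X(\Qb).
\end{equation}
\item[(b)] Let $v\mid\infty$, and let $x,y\in Y$ be at hyperbolic distance $d>0$. Then
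\[
g_v(x,y)=\log^+(1/d)+O(1+e_v(x)+e_v(y)).
\]
If $d\geq8$, then $g_v(x,y)\leq O(e^{-d/50}+e_v(x)+e_v(y))$.
\item[(c)] For $x\in Y(\Qb)$ we have $\sum_ve_v(x)\ll H(x)/p$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $v\mid\infty$. Denote by $V\asymp g$ the area of $Y(\CC)$ and by $K_t$ its heat kernel. Then
\[
g_v(x,y)=2\pi\int_0^\infty\Big(K_t(x,y)-\frac1V\Big)dt-\phi(x)-\phi(y)+O(1/N).
\]
Here $\phi$ is the potential of $\mu_v$. The function $N\phi$ is pulled back from a fixed function on $Y(1)$, of size $O(\log(2+\operatorname{Im}\tau))$ on the standard fundamental domain.

The group $\Gamma_1(p)$ has no torsion and no short closed geodesics. So a disc of radius $1$ in the upper half-plane contains $O(1+b_v(y))$ lifts of $y$, and when there are several they are evenly spaced along a horocycle. A disc of radius $\rho$ therefore contains $O((1+b_v(y))e^\rho)$ lifts. The heat kernel of the plane is $O(t^{-1}e^{-\rho^2/4t})$ at distance $\rho$. Hence $K_1(y,y)\ll1+b_v(y)$, and
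\[
2\pi\int_0^1K_t(x,y)\,dt=\log^+(1/d)+O(1+b_v(y)).
\]
For $d\geq 8$ we also get $\int_0^{d/8}K_t(x,y)\,dt\ll(1+b_v(y))e^{-d/2}$. Selberg's bound $\lambda_1\geq3/16$ \cite{selberg} gives
\[
|K_t(x,y)-1/V|\ll e^{-3t/16}(1+b_v(x)+b_v(y))\qquad(t\geq1).
\]
This proves (b).

Off the support of $\mu_v$, the function $g_v$ is superharmonic in each variable. So its minimum is attained with $|j(x)|=|j(y)|=1$, where $b_v\ll1$. Using $K_t\geq0$ for $t\leq20\log p$, and Selberg's bound beyond, we get $g_v\geq-O((\log p)/g)$. With \eqref{atp} and \eqref{pairing}, this proves (a).

For (c), let $\sigma$ be a cusp of width $w$, placed at infinity. The minimum principle on the cusp disc gives $g_v(z,\sigma)+\gamma_v\geq2\pi\max(\operatorname{Im}z-2,0)/w$ on the upper half-plane. Average this over the hyperbolic circle of radius $5\log p$ about a lift $\tau$ of $x$. The mean of $\operatorname{Im}z$ is $\operatorname{Im}\tau$, and the mean of $\min(\operatorname{Im}z,2)\leq\sqrt{2\operatorname{Im}z}$ is $O(p^{-2}\sqrt{\operatorname{Im}\tau})$. Moreover, $g_v(\cdot,\sigma)+\phi$ has constant hyperbolic Laplacian, of size $O(1/N)$. For the best choice of $\sigma$ and $\tau$ we obtain
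\[
b_v(x)\leq g_v(x,\sigma)+\gamma_v+O((\log p+\log^+|j(x)|_v)/N).
\]
At finite places this holds without the error term. Now (c) follows, because \eqref{pairing} gives
\[
\sum_\sigma\sum_v(g_v(x,\sigma)+\gamma_v)=(p-1)\Big(h_\xi(x)+\sum_v\gamma_v\Big)\ll H(x)/p. \qedhere
\]
\end{proof}

\subsection{The height of a single point}
Let $x\in Y(\Qb)$. For finite $v$, let $D_v(x)$ be the largest open disc about $x$ in $Y$. This is the residue disc of $x$, unless that disc contains a cusp, in which case it is $\{|s-s(x)|_v<|s(x)|_v\}$. Give $\Omega_x$ a second norm, by requiring $\|dt\|_v=1$ when $t$ identifies $D_v(x)$ with the unit disc. At archimedean places take the hyperbolic norm. Let $\omega(x)$ be the degree of $\Omega_x$ for these norms.

\begin{lemma}\label{norm}
For all $x\in Y(\Qb)$ we have $|x|^2\asymp\omega(x)\asymp H(x)$.
\end{lemma}
\begin{proof}
By \eqref{adjunction}, \eqref{atp} and Lemma \ref{green}, we have $|x|^2=\omega(x)+O(1+H(x)/p)$. So it suffices to estimate $\omega(x)$.

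Write $x=(E,R)$ and $E'=E/\langle R\rangle$. At a finite place, let $u$ be a coordinate on the deformation disc of $E$, centred at $E$; in the multiplicative case take $u=q/q(E)-1$. Define $u'$ likewise for $E'$. By the Kodaira--Spencer isomorphism, the generators $du$ and the hyperbolic norms give $\Omega_x$ the degree $2h_F(E)+O(1)$. The generators $du'$ give it the degree $2h_F(E')+O(1)$. For $v\nmid p$ we have $\|du\|_v=\|du'\|_v=1$. We claim that for $v\mid p$,
\[
\|du\|_v\geq|p|_v^3\quad\text{and}\quad\|du\|_v\|du'\|_v\leq|p|_v .
\]
Granting this,
\[
h_F(E)+h_F(E')+\tfrac12\log p-O(1)\leq\omega(x)\leq2h_F(E)+O(\log p),
\]
which proves the lemma.

Over the disc $u=p^3t$, lift $R$ to a section congruent to $R$ modulo $p^3t$. Its multiple by $p$ is $p$ times a point of the formal group divisible by $p^2t$. Subtracting that point gives a torsion section. So this disc maps into $D_v(x)$, and the Schwarz lemma gives the first inequality.

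In the ordinary and multiplicative cases, one of the two Serre--Tate or Tate parameters is the $p$th power of the other, which gives the second inequality. In the supersingular case, the deformation ring of $E\to E'$ is $W[[a,b]]/(ab-p)$, with dualising sheaf generated by $da/a$. As the branches are the graph of Frobenius and its transpose, $du$ vanishes on one of them and $du'$ on the other. So $du\otimes du'$ is divisible by $ab\,(da/a)^2=p\,(da/a)^2$. Finally $\|da/a\|_v\leq1$, since $a$ has no zero on $D_v(x)$.
\end{proof}

\section{A determinant of modular units}\label{determinant}
\subsection{A zero estimate}
For $1\leq a<p/2$, consider the function
\[
f_a:=\frac{\wp(aR)-\wp(R)}{\wp(2R)-\wp(R)}
\]
on $X$. For $a\neq b$, the difference $f_a-f_b$ is, up to a root of unity, a product of boundedly many Siegel functions and their inverses. By the standard estimates for these \cite{kl,bilu}, it is a modular unit, of order $O(w)$ at a cusp of width $w$, and
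\begin{equation}\label{units}
\big|\log|f_a-f_b|_v\big|\ll\log^+|j|_v+\epsilon_v\log p .
\end{equation}
Here $\epsilon_v=1$ if $v\mid p\infty$, and $\epsilon_v=0$ otherwise.

\begin{definition}
Points $(E,R)$ and $(E',R')$ are \emph{$k$-linked} if there are an isogeny $\varphi\colon E\to E'$ of degree at most $\min(4k^2,p)$ and an integer $1\leq m\leq2k$ with $\varphi(R)=mR'$.
\end{definition}

In this section, $c_0>0$ is a small absolute constant, and $k,t$ are positive integers with
\begin{equation}\label{kt}
12t\leq k\leq c_0\sqrt{pt}.
\end{equation}
In particular $k\leq c_0^2p/12$. We fix points $x=(E,R)$ and $y=(E',R')$ of $Y(\Qb)$ which are not $k$-linked.

\begin{lemma}\label{zero}
No non-zero polynomial $\Phi(Z,W)$ of degree at most $k$ in each variable satisfies $\partial_W^r\Phi(f_a(y),f_a(x))=0$ for all $p/4<a<p/2$ and $0\leq r<t$.
\end{lemma}
\begin{proof}
We first show that an irreducible curve of degree at most $\delta\leq k$ in each variable contains $O(\delta\sqrt p)$ of the points $(f_a(y),f_a(x))$. We may assume that $8\delta^2<p$. The preimage of the curve in $E'\times E$ has at most four components $C$, each with $C^2\leq8\delta^2$. Let $\Sigma=\langle(R',R)\rangle$, and suppose that $C$ contains $M\geq1$ points of $\Sigma$.

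If $C$ is not stable under $\Sigma$, then intersecting it with its translates gives $M(M-1)\leq pC^2$, as required. If $C$ is stable, then $p\mid C^2$, so $C^2=0$ and $C$ is an elliptic subgroup containing $\Sigma$. Its projections $\alpha\colon C\to E$ and $\beta\colon C\to E'$ are isogenies of degree at most $2\delta$. Then $\beta\alpha^\vee(R)=(\deg\alpha)R'$, so $x$ and $y$ are $k$-linked, a contradiction.

Now suppose that $\Phi$ exists. Remove its factors that depend only on $Z$, discarding at most $k$ points. Write what remains as $\prod\Phi_i^{m_i}$, with $\Phi_i$ irreducible and $\delta_i$ the larger of its two degrees. At each point, the order of $\Phi_i$ in $W$ is at most one more than the local intersection number of $\Phi_i$ and $\partial_W\Phi_i$. By B\'ezout's theorem,
\[
pt\ll\sum_im_i(\delta_i\sqrt p+\delta_i^2)\ll k\sqrt p+k^2\ll c_0pt .
\]
This is false when $c_0$ is small.
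\end{proof}

\subsection{The determinant}
\begin{proposition}\label{det}
Under these assumptions, $\ip xy\geq-O\big((H(y)+tH(x))/k\big)$.
\end{proposition}
\begin{proof}
For a variable point $z\in Y$, consider the $k^2$ functions
\[
\frac1{(Z-f_b(z))(W-f_{b'}(x))},\qquad1\leq b,b'\leq k .
\]
Over their common denominator, the numerators form a basis of the polynomials of degree less than $k$ in each variable. Form the matrix with these functions as columns, whose rows are given by applying $\partial_W^r/r!$ at $(f_a(z),f_a(x))$, with $a,r$ as in Lemma \ref{zero}. Its entries are
\[
\pm(f_a(z)-f_b(z))^{-1}(f_a(x)-f_{b'}(x))^{-1-r}.
\]
By Lemma \ref{zero}, some $k^2\times k^2$ minor $F(z)$ has $F(y)\neq0$.

Near $z=x$ we may change, regularly and invertibly, to any fixed basis of numerators. Take one containing the polynomials $(Z-W)^\nu Z^i$ with $k/3\leq\nu<k/2$ and $0\leq i<k/2$. Each of these $\gg k^2$ columns vanishes at $z=x$ to order at least $k/3-t\geq k/4$. Hence $m:=\operatorname{ord}_xF\gg k^3$.

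The divisor $D=\operatorname{div}F+Ck^2j^*(\infty)$ is effective for a suitable absolute constant $C$. It has class zero and degree $O(k^2g)$. Jensen's formula and \eqref{units} give
\[
h_\xi(D)=\sum_v\int\log|F|_v\,d\mu_v\ll k^2tH(x).
\]
As $y$ is not in the support of $D$, we can apply \eqref{mumford} to $y$ and each point of $D-mx$. This yields
\[
0=\ip Dy\leq m\ip xy+O(k^2H(y)+k^2tH(x)).\qedhere
\]
\end{proof}

\section{Isogenous points}\label{isogenous}
\subsection{Scalar congruences}
Some congruences between isogenous curves are unavoidable. For example, the Tate curves with parameters $q$ and $-q$ agree modulo $2$. We now isolate the congruences of this kind.

Let $v\mid\ell$ with $\ell\neq p$, and let $x=(E,R)$ and $y=(E',R')$ be distinct points of $Y(\Qb)$.
\begin{itemize}
\item If both curves have good reduction, let $\kappa_v(x,y)$ be the largest value of $-\log|\pi|_v$ such that some quasi-isogeny $\theta\colon E\to E'$ reduces modulo $\pi$ to an isomorphism $(E,R)\to(E',R')$.
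\item If $x,y$ lie in the residue disc of the same cusp, and $s(y)/s(x)$ is a root of unity $\zeta$ of $\ell$-power order, let $\kappa_v(x,y):=-\log|1-\zeta|_v$.
\end{itemize}
If there is no such $\theta$ or $\zeta$, put $\kappa_v(x,y):=0$. Then $\kappa_v\leq i_v$, and $\kappa_v(x,z)\geq\min(\kappa_v(x,y),\kappa_v(y,z))$. We set $\kappa:=\sum_{v\nmid p\infty}\kappa_v$.

Suppose that $\kappa_v(x,y)>0$. In the first case write $\theta=\psi/m$, with $\psi$ cyclic of degree $m^2$. The group $\psi(E[m])$ is cyclic of order $m$ and vanishes modulo $\pi$. So $m=\ell^k$ with $k\geq1$, and the usual bound for torsion in formal groups gives
\begin{equation}\label{kappabound}
\kappa_v(x,y)\leq\frac{\log\ell}{\ell^{k-1}(\ell-1)} .
\end{equation}
In the second case the same holds, with $\ell^k$ the order of $\zeta$ and $\psi$ induced by $z\mapsto z^{\ell^k}$. In both cases $\theta=\psi/\ell^k$ takes $R$ to $R'$.

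\begin{lemma}\label{entropy}
For $n\geq2$ distinct points $x_i\in Y(\Qb)$ and real $c_i\geq0$, we have
\[
\sum_{i\neq i'}c_ic_{i'}\kappa(x_i,x_{i'})\ll(\log n)\sum_ic_i^2 .
\]
\end{lemma}
\begin{proof}
By averaging, we may fix one place above each $\ell\neq p$, write $\kappa_\ell$ for the function at that place, and replace $\kappa$ by $\sum_\ell\kappa_\ell$. Join two points when some $\kappa_\ell$ is positive on them. We may assume that the resulting graph is connected and that $\sum c_i^2=1$.

Composing the quasi-isogenies $\theta$ around a cycle gives an element $\alpha\in\operatorname{End}(E)\otimes\Q$ of norm $1$. We claim that $\alpha=\pm1$. This is clear unless $E$ has CM. In that case, at the chosen place above $\ell$, each $\theta$ induces an isomorphism on the $\ell$-divisible groups of the reductions. Each $\theta$ is also integral at $p$. So $\alpha$ is an algebraic integer, and hence a root of unity. As $\alpha R=\pm R$ and $p>3$, the claim follows.

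The $\theta$ therefore identify our points with distinct vertices in the product over $\ell\neq p$ of the Bruhat--Tits trees. If $\kappa_\ell(x,y)>0$, then $x$ and $y$ differ only in the $\ell$-coordinate, where their distance is $2k$, with $k$ as in \eqref{kappabound}. In particular, the primes $\ell>n$ contribute $O(\log n)$ in total.

Fix $\ell\leq n$, and consider an \emph{$\ell$-fibre}: the set of our points with given coordinates away from $\ell$. Rescale and order its non-zero weights so that $c_1\geq c_2\geq\cdots$ and $\sum c_r^2=1$. Then $c_r^2\leq1/r$, so $\sum c_r^2\log r$ is at most the entropy of the distribution $(c_r^2)$.

For $k\geq1$, the condition $\kappa_\ell>(\log\ell)/(\ell^k(\ell-1))$ divides the fibre into classes. These have diameter at most $2k$ and even mutual distances, so each has at most $3\ell^k$ elements. The contribution of $\kappa_\ell$ on the fibre is at most
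\[
\sum_{k\geq1}\frac{2\log\ell}{\ell^k}\sum_{\mathcal C}\Big(\sum_{r\in\mathcal C}c_r\Big)^2,
\]
where $\mathcal C$ runs over the classes for $k$. For any positive non-decreasing sequence $w_r$, Cauchy--Schwarz gives
\[
\Big(\sum_{r\in\mathcal C}c_r\Big)^2\leq\Big(\sum_{r\in\mathcal C}w_rc_r^2\Big)\sum_{r\leq3\ell^k}w_r^{-1}.
\]
Take $w_r=1+\ell\log r/\log\ell$ if $k=1$, and $w_r=\min(r,\ell^k)^{1/2}$ if $k\geq2$. The last sum is then $O(1)$, respectively $O(\ell^{k/2})$. So the fibre contributes
\[
\ll\sum_rc_r^2\Big(\frac{\log\ell}\ell+\log r+\log\ell\sum_{k\geq2}\min(1,r/\ell^k)^{1/2}\Big)\ll\frac{\log\ell}\ell+\sum_rc_r^2\log r .
\]

Now let $\mathbf x$ be the random point equal to $x_i$ with probability $c_i^2$, using the original weights. Summing over the fibres, $\kappa_\ell$ contributes
\[
\ll\frac{\log\ell}{\ell}+\operatorname{Ent}\big(\mathbf x_\ell\mid(\mathbf x_{\ell'})_{\ell'\neq\ell}\big).
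\]
By the chain rule, these conditional entropies sum to at most $\operatorname{Ent}(\mathbf x)\leq\log n$. Finally, $\sum_{\ell\leq n}(\log\ell)/\ell\ll\log n$.
\end{proof}

\subsection{A lower bound for all pairs}
Put $\eta:=1/500$.
\begin{proposition}\label{allpairs}
For all distinct $x,y\in Y(\Qb)$,
\[
\ip xy\geq-\min(\kappa(x,y),\log p)-O\big(p^{-\eta}(H(x)+H(y))\big).
\]
\end{proposition}
\begin{proof}
Let $k=\lfloor p^{1/20}\rfloor$. By Proposition \ref{det} with $t=1$, we may assume that $x=(E,R)$ and $y=(E',R')$ are $k$-linked. So $\varphi(R)=mR'$, with $n:=\deg\varphi\leq4k^2$ and $m\leq2k$. We bound each $g_v(x,y)$ from above, and then use \eqref{pairing} and Lemma \ref{green}(c).

\emph{Finite places.} By \eqref{atp} it suffices to bound $i_v$, so suppose that $x$ and $y$ lie in one residue disc.

First suppose that this disc contains a cusp. Either $i_v(x,y)\leq b_v(x)$, or $\zeta:=s(y)/s(x)$ reduces to $1$. In the latter case the isogeny gives $q(x)^a=q(y)^b$ with $ab=n$, and valuations force $a=b$. So $\zeta$ is a root of unity of order dividing $pa$, and $i_v(x,y)=b_v(x)-\log|1-\zeta|_v$. The last term is $O((\log p)/p)$ if $v\mid p$. Otherwise it is at most $\min(\kappa_v(x,y),-\log|n|_v)$.

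If the disc contains no cusp, then the universal curve has good reduction over it, and $E,E'$ have the same reduction. We claim that the endomorphism $\overline\varphi-m$ of this reduction is zero. Its degree is at most $16k^2<p$, so it suffices to show that $p$ divides the degree. This is clear if $R$ has non-zero reduction. Otherwise $v\mid p$, and the formal coordinate of the universal point of order $p$ has no zero on the disc. The ratio of its values at $x$ and $y$ therefore reduces to $1$. Then $\varphi(R)=mR'$ shows that $\overline\varphi-m$ is inseparable, proving the claim.

If $v\mid p$, it follows that $\varphi$ kills $E[m]$. Then $\varphi/m$ is an isomorphism and $x=y$, a contradiction. If $v\nmid p$, then by rigidity $\varphi/m$ reduces to the isomorphism between the two pairs modulo any $\pi$ for which they are congruent. So $i_v(x,y)\leq\min(\kappa_v(x,y),-\log|n|_v)$, by the argument for \eqref{kappabound}.

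In total, the finite places contribute at most $\min(\kappa(x,y),\log p)+O(H(x)/p)$.

\emph{Archimedean places.} Let $d$ be the distance from $x$ to $y$. If $d\geq\frac1{10}\log p$, then Lemma \ref{green}(b) gives $g_v(x,y)\leq O(p^{-\eta}+e_v(x)+e_v(y))$, which suffices.

Otherwise, identify the period lattices of $E$ and $E'$ along a shortest path. Then $R$ and $R'$ are both given by $r/p$ for one lattice vector $r$. Use the norm of covolume $1$ defined by $E$. The isogeny $\varphi$ becomes an integral matrix $M$ of determinant $n$ and operator norm $\sqrt n\,e^{d/2}$, with $Mr\equiv mr \pmod p$. So $\|M-m\|\leq p^{1/8}$ and $p\mid\det(M-m)$. Since $x\neq y$, the matrix $M-m$ has rank exactly one. Write
\[
M-m=\lambda\,a_1\det(a_2,\cdot),
\]
with $a_1,a_2$ primitive and $\lambda\in\Z_{\geq1}$. As $p\mid\lambda\det(a_2,r)$, the width of the cusp defined by $a_2$ divides $\lambda$. Thus
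\begin{equation}\label{short}
b_v(x)\geq\frac{2\pi}{\lambda|a_2|^2}\quad\text{and}\quad\lambda|a_1||a_2|\leq p^{1/8}.
\end{equation}

If $n\neq m^2$, then $M$ has the distinct eigenvalues $m$ and $n/m$, whence $d\gg k^{-2}$. If $n=m^2$, then $a_1=\pm a_2$ and $2m\sinh(d/2)=\lambda|a_2|^2\geq2\pi/b_v(x)$. In both cases Lemma \ref{green}(b) gives $g_v(x,y)\ll\log p+e_v(x)+e_v(y)$.

These places are rare. If $|a_1|^2<p^{-1/4}$, then $\log|j(x)|_v\gg p^{1/4}$. If not, then \eqref{short} gives $b_v(x)\geq p^{-1/2}$. By Lemma \ref{green}(c), their total weight is $O(p^{-1/4}H(x))$. So they contribute $O(p^{-1/5}(H(x)+H(y)))$.
\end{proof}

\section{Points of very different heights}\label{vojta}
\subsection{Line bundles on $X\times X$}
For $p\nmid n$, let $C_n\subset X\times X$ be the irreducible correspondence given by cyclic $n$-isogenies. Let $\T\subset\operatorname{End}(J)\otimes\Q$ be the algebra generated by the $C_n$ and the diamond operators $\langle a\rangle$. It is commutative, defined over $\Q$, and stable under the Rosati involution $*$.

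For endomorphisms $S,T$ of $J_{\Qb}$, let $(S,T)$ be the real part of the trace of $ST^*$ on $\operatorname{Lie}J$, and put $\|T\|^2=(T,T)$. The height machine gives
\begin{equation}\label{machine}
\ip{Sz}{Tz}=(2(S,T)+o(1))\,h_\xi(z)\qquad\text{as }h(z)\to\infty .
\end{equation}
Let $\overline\xi_1,\overline\xi_2$ be the pull-backs of $\overline\xi$ to $X\times X$. For $T\in\T$, let $\overline P_T$ be the pull-back of the canonically metrised Poincar\'e bundle whose height at $(x,y)$ is $-\ip{Tx}y$.

Let $\Gamma\subset(X\times X)_{\Qb}$ be an irreducible curve other than a fibre. Put $d_i=\Gamma\cdot\xi_i$, and let $S$ be the endomorphism of $J$ induced by $\Gamma$. Then $P_T\cdot\Gamma=-2(T,S)$, and for two such curves
\begin{equation}\label{intersection}
\Gamma\cdot\Gamma'=d_1d_2'+d_2d_1'-2(S,S').
\end{equation}
Adjunction and the Hurwitz formula give $\Gamma^2\geq-(2g-2)d_1$, so
\begin{equation}\label{hurwitz}
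\|S\|^2\leq d_1d_2+gd_1 .
\end{equation}
By Cauchy--Schwarz, for positive $u_1,u_2$ we deduce that
\begin{equation}\label{nef}
(u_1\xi_1+u_2\xi_2\pm P_T)\cdot\Gamma\geq0\quad\text{if }u_1u_2\geq4\|T\|^2\text{ and }u_1\geq4\|T\|\sqrt{g/d_1}.
\end{equation}

The Deligne pairing of $\overline P_T$ with itself along the first projection has height function $-|Tz|^2$, and $|T^*z|=|Tz|$. By equidistribution of small points \cite[\S6]{clt},
\begin{equation}\label{aT}
a(T):=-\overline\xi_1\cdot\overline P_T^2=-\overline\xi_2\cdot\overline P_T^2=\lim|Tz|^2,
\end{equation}
where $z$ runs through distinct points for which $j(z)$ is a root of unity.

We use the following facts on arithmetic volumes of adelic line bundles on a surface \cite{yuan}, \cite[\S5.2]{yz}. The volume is continuous, and equals $\overline M^3$ for nef $\overline M$. For nef $\overline M$ and $\overline A$, Yuan's inequality states that $\vol(\overline M-\overline A)\geq\overline M^3-3\overline M^2\overline A$. For big $\overline L$, Fujita approximation states that $\vol(\overline L)$ is the supremum of $\overline M^3$, over nef $\overline M$ on birational models with $\overline L-\overline M$ effective. We write $\overline L(b)$ for the twist that adds the constant $b$ to the height.

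\begin{lemma}\label{volume}
Let $\overline L=u_1\overline\xi_1+u_2\overline\xi_2+\overline P_T$, with $L$ ample. Then $\vol(\overline L(b))\geq\overline L^3+3bL^2$ for all $b\geq0$.
\end{lemma}
\begin{proof}
For rational $\varepsilon>0$, let $\overline A_1$ and $\overline A$ be the nef bundles, pulled back from the first and second factor, with heights $\varepsilon|Tx|^2/2$ and $|y|^2/(2\varepsilon)$. Then $\overline A_1+\overline P_T+\overline A$ is nef, being pulled back from the canonical bundle on $J$ that defines the N\'eron--Tate height. By continuity, it suffices to prove the inequality for $\overline L'=\overline L+\overline A_1$. Since $\vol(\overline L'(b))-3bL'^2$ is non-increasing in $b$, we may take $b$ as large as we like.

Put $\overline L_s=\overline L'(b)+s\overline A$ for $0\leq s\leq1$. These bundles are big, and $\overline L_1$ is nef. Let $\overline B_s$ be the constant twist of $(1-s)\overline A$ whose intersection number with $\overline A$ on the second factor is zero. For large $b$, all the bundles $\overline L_s+\overline B_s$ are nef. So if $\overline M$ is nef and $\overline L_s-\overline M$ is effective, then
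\[
(\overline L_s^2-\overline M^2)\,\overline A=(\overline L_s-\overline M)(\overline L_s+\overline B_s+\overline M)\,\overline A\geq0 .
\]
Yuan's inequality and Fujita approximation now give
\[
\vol(\overline L_{s-s'})\geq\vol(\overline L_s)-3s'\,\overline L_s^2\overline A\qquad(0\leq s'\leq s).
\]
Summing over finer and finer subdivisions of $[0,1]$, we obtain
\[
\vol(\overline L_0)\geq\overline L_1^3-3\int_0^1\overline L_s^2\overline A\,ds=\overline L_0^3.\qedhere
\]
\end{proof}

\subsection{An equivariant Vojta inequality}
We let the diamond operators act diagonally on $X\times X$.

\begin{proposition}\label{gap}
There is an absolute constant $c_1>0$ with the following property. Let $T\in\T$ with $\|T\|\leq p^2$, and let $u_1,u_2>0$ be such that both classes $u_1\xi_1+u_2\xi_2\pm P_T$ are nef. Let $x,y\in Y(\Qb)$ satisfy $|\ip{Tx}y|\geq G\geq1$, and suppose that the Galois conjugates of $(x,y)$ meet at least $r$ diamond orbits. If
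\[
u_1H(x)+u_2H(y)\leq c_1gG,\qquad u_1\geq rG/H(x),\qquad u_2\geq prG/H(y),
\]
then
\[
prG^3\ll(u_1+u_2)\,a(T)\,H(x)H(y).
\]
\end{proposition}
\begin{proof}
We may assume that the $u_i$ are rational and that $\ip{Tx}y\geq G$. Put $\overline L_\pm=2u_1\overline\xi_1+2u_2\overline\xi_2\pm\overline P_T$. Sections will always have norm at most $1$ at the finite places, and their \emph{size} is the archimedean supremum norm.

For roots of unity $\zeta,\zeta'$, the $\overline L_\pm$-heights of the points of $j^{-1}(\zeta)\times j^{-1}(\zeta')$ sum to zero. So the points of non-positive height are Zariski dense, and no multiple of $\overline L_\pm$ has a non-zero section of size less than $1$. In particular $\vol(\overline L_-)=0$, and Lemma \ref{volume} gives $\overline L_-^3\leq0$. Since $\overline L_+^3+\overline L_-^3=-12(u_1+u_2)a(T)$, we find that
\begin{equation}\label{cube}
\overline L_+^3\geq-12(u_1+u_2)a(T).
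\end{equation}

Let $\mathcal Z$ be a union of $r$ diamond orbits of conjugates of $(x,y)$. All its points have the same heights. As diamond stabilisers on $Y$ have order at most $3$, the set $\mathcal Z$ has $\gg pr$ points. They have at most $pr$ different second coordinates, each occurring at most $3r$ times.

Let $F\neq0$ be a section of $n\overline L_+$ of size at most $e^{nG/4}$, and let $z=(x',y')\in\mathcal Z$. Choose a minimal pair $(i_1,i_2)$ for which the Taylor coefficient of $F$ at $z$ is non-zero. This coefficient is an element of $L_+^{\otimes n}|_z\otimes\Omega_{x'}^{\otimes i_1}\otimes\Omega_{y'}^{\otimes i_2}$, and we bound it at each place by Cauchy's inequality.

At finite places we use $D_v(x')\times D_v(y')$. On this polydisc $\overline L_+$ has a generator of constant norm, because $\log^+|j|_v$ is constant on each disc, and each disc maps into a translate of the kernel of reduction of $J$.

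At archimedean places we use discs of hyperbolic radius $p^{-C}$ in the upper half-plane. The curvature of $\overline P_T$ is at most $p^{O(1)}$ in the hyperbolic metric, by the trivial sup-norm bound for cusp forms. So for a suitable absolute $C$, there is a generator of $\overline L_+$ whose log-norm varies by
\[
O\big(u_1(1+\log^+|j(x')|_v)/g+u_2(1+\log^+|j(y')|_v)/g+1/p\big).
\]

The $\overline L_+$-height of $z$ is at most $-G+O(c_1G)$. If $c_1$ is small, the product formula and Lemma \ref{norm} therefore give
\[
nG/4\leq i_1(\omega(x)+O(\log p))+i_2(\omega(y)+O(\log p))\ll i_1H(x)+i_2H(y).
\]
Thus, for a small absolute $c_2>0$, put $\sigma_1=c_2G/H(x)$ and $\sigma_2=c_2G/H(y)$. Then all Taylor coefficients of $F$ with $i_1<n\sigma_1$ and $i_2<n\sigma_2$ vanish, at every point of $\mathcal Z$.

For large and divisible $n$, these conditions on $H^0(nL_+)$ are independent. Indeed, by Riemann--Roch, $nu_2\xi/2$ separates jets of order $n\sigma_2$ at any $pr$ points, and $nu_1\xi/2$ separates jets of order $n\sigma_1$ at any $3r$ points. The remaining class $L_+-u_1\xi_1/2-u_2\xi_2/2$ is ample, so its $n$th multiple has a section with no zero on $\mathcal Z$.

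Hence the sections of size at most $e^{nG/4}$ span a space of dimension at most
\[
n^2\big(L_+^2/2-\#\mathcal Z\,\sigma_1\sigma_2+o(1)\big).
\]
Their mutual distances are at least $1$, so their number is at most $1+2e^{nG/4}$ raised to this dimension. It follows that
\[
\vol(\overline L_+(G/4))\leq\tfrac34G\,\big(L_+^2-2\,\#\mathcal Z\,\sigma_1\sigma_2\big).
\]
By Lemma \ref{volume}, we get $\overline L_+^3\leq-\frac32G\,\#\mathcal Z\,\sigma_1\sigma_2$. Comparing with \eqref{cube} proves the proposition.
\end{proof}

Propositions \ref{det} and \ref{gap} (with $T=1$) will just fail to overlap when one of the two points has CM. In that case we need a better operator.

\begin{lemma}\label{hecke}
Let $U$ be a sum of distinct correspondences $\langle a\rangle C_n$, of total degree $m\leq p^\eta$. Then $\|U\|^2\ll gm$ and $a(U)\ll m\log p$. Moreover, $Cg\,\xi_1+u_2\xi_2\pm P_U$ is nef for all $u_2\geq m$, where $C$ is a suitable absolute constant.
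\end{lemma}
\begin{proof}
The first bound follows from \eqref{intersection} and \eqref{hurwitz}. For all but finitely many $z$ in \eqref{aT}, the divisor $Uz$ consists of $m$ distinct points with $H\ll\log p$. So the second bound follows from Lemma \ref{norm} and \eqref{mumford}.

For nefness, let $\Gamma,d_1,d_2,S$ be as above. By \eqref{nef}, we may assume that $d_1\leq c_3p^\eta$, with $c_3$ a small absolute constant. Let $z$ be a point of height tending to infinity. Then $\Gamma z$ consists of $d_1$ distinct points, whose heights sum to $(d_2+o(1))h(z)$. Lemma \ref{norm} and Proposition \ref{allpairs} give $|\Gamma z|^2\gg d_2h(z)$. By \eqref{machine} and \eqref{hurwitz},
\[
gd_2\ll\|S\|^2\leq d_1d_2+gd_1,
\]
so $d_2\ll d_1$.

Next apply Proposition \ref{allpairs} to the terms of $\ip{Uz}{\Gamma z}$, noting that pairs of equal points contribute positively. With \eqref{machine}, this gives $(U,S)\geq-O(gmd_1p^{-\eta})\geq-O(gd_1)$. In the other direction, at most one component of $U$ equals $\Gamma$, so \eqref{intersection} and \eqref{hurwitz} give $(U,S)\leq O(gd_1)$. Hence $|P_U\cdot\Gamma|\ll gd_1$, as required.
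\end{proof}

\subsection{Proof of the main theorems}
Put $\delta:=\eta/40=1/20000$.

\begin{proposition}\label{twopoints}
For all distinct $x,y\in Y(\Qb)$,
\[
|\ip xy|\leq\kappa(x,y)+O\big(p^{-\delta/3}\sqrt{H(x)H(y)}\big).
\]
\end{proposition}
\begin{proof}
Assume that $H(x)\leq H(y)$, and put
\[
\rho:=\sqrt{H(y)/H(x)},\qquad\vartheta:=|\ip xy|/\sqrt{H(x)H(y)} .
\]
Then $\vartheta\ll1$ by Lemma \ref{norm}, and we may assume that $\vartheta\geq p^{-1/5}$. If the two elliptic curves are related by an isogeny of degree at most $p$, then $\rho\ll1$, and \eqref{mumford} and Proposition \ref{allpairs} suffice. So assume that they are not.

\emph{Step 1.} Suppose that $\rho\leq p^{1-\delta}$. Apply Proposition \ref{det} with $t=\min(\lceil\rho^2\rceil,\lfloor c_0^2p/200\rfloor)$ and $k=\lfloor c_0\sqrt{pt}\rfloor$. Together with \eqref{mumford}, this gives $\vartheta\ll p^{-1/2}+\rho/p\ll p^{-\delta}$.

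\emph{Step 2.} From now on $\rho>p^{1-\delta}$. Let $d$ be the degree of the image of $x$ in $X_0(p)$, and put $r=\min(d,\lfloor\sqrt p\rfloor)$. We apply Proposition \ref{gap} with $T=1$, $G=|\ip xy|$ and
\[
u_1=C(g+\rho/\vartheta+r\vartheta\rho),\qquad u_2=\frac{c_1g\vartheta}{2\rho}.
\]
For large $C$, nefness follows from \eqref{nef}. The other hypotheses hold because $G/H(x)=\vartheta\rho$ and $G/H(y)=\vartheta/\rho$. Since $a(1)\ll\log p$, we obtain
\[
pr\vartheta^3\rho H(x)\ll(g+\rho/\vartheta+r\vartheta\rho)\log p .
\]
The last two terms on the right are negligible compared with the left side. So
\[
\vartheta^3\ll\frac{p\log p}{r\rho H(x)} .
\]
We are done unless $r\rho H(x)\leq p^{1+2\delta}$.

\emph{Step 3.} In the remaining case, $\rho\leq p^{1+2\delta}$ and $dH(x)\leq p^{3\delta}$. By \eqref{mumford} and our lower bound on $\vartheta$, the pairing $\ip xy$ is negative.

Write $x=(E,R)$. The curves $E$ and $E/\langle R\rangle$ are defined over a field of degree $d$. By the isogeny theorem of Gaudron and R\'emond \cite[Th\'eor\`eme 1.4]{gr}, there is an isogeny between them of degree at most
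\[
10^7d^2(\max(h_F(E),985)+4\log d)^2<p.
\]
Hence $\langle R\rangle$ is the $p$-part of the kernel of an endomorphism of $E$. So $E$ has CM by an order $\mathcal O$, of discriminant $-D$ say, and $\langle R\rangle$ is stable under $\mathcal O$. Some conjugate of $j(E)$ has $\log^+|j|\geq\pi\sqrt D-O(1)$, so $D\ll(dH(x))^2\leq p^{6\delta}$.

Put $B=p^{15\delta}$. Up to sign, $\mathcal O$ has $M\asymp B/\sqrt D$ primitive elements $\alpha$ of norm at most $B$. Write $\alpha R=a_\alpha R$, and put
\[
U:=\sum_\alpha\langle a_\alpha\rangle^{-1}C_{\operatorname{Nm}\alpha}.
\]
The summands are distinct, since a non-zero $\alpha\pm\beta$ has norm less than $p$ and so cannot kill $R$. The total degree $m$ of $U$ satisfies $m\ll MB\log p$, so $m\leq p^\eta$.

Each summand passes through $(x,x)$. Hence $Ux-Mx$ is effective, and its points have $H\ll H(x)$, so they differ from $y$. By \eqref{mumford},
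\[
\ip{Ux}y\leq M\ip xy+O(mH(y)/g)\leq-G,\qquad\text{where }G:=\tfrac12M\vartheta\sqrt{H(x)H(y)}.
\]
We apply Proposition \ref{gap} with $T=U$, $r=1$, $u_1=Cg$ and $u_2=c_1gM\vartheta/(4\rho)$. Here $m\leq u_2\leq g$, so Lemma \ref{hecke} provides the nefness, and the other hypotheses are clear. We obtain
\[
pM^3\vartheta^3\rho H(x)\ll gm\log p .
\]
Therefore $\vartheta^3\ll p^\delta B(\log p)/M^2\ll p^\delta D(\log p)/B\ll p^{-7\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
The estimate for $|x_i|^2$ is Lemma \ref{norm}. By Proposition \ref{twopoints} and Lemma \ref{entropy},
\[
\sum_{i\neq i'}|c_ic_{i'}\ip{x_i}{x_{i'}}|\ll(\log n)\sum_ic_i^2+np^{-\delta/3}\sum_ic_i^2H(x_i).
\]
Now use $|x_i|^2\gg H(x_i)\geq\log p$ and $np^{-\delta/3}\leq p^{-1/150000}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $c$ is small enough, the error term in Theorem \ref{orth} has absolute value less than $1/2$ for $n\leq p^c$. With Lemma \ref{norm} for $n=1$, this proves the theorem for algebraic points. A relation among complex points is defined over a finitely generated $\Qb$-algebra. It specialises to a relation among algebraic points, which we can keep distinct and non-cuspidal.
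\end{proof}

\section{Applications}\label{applications}
In this section, $p$ is large and $c$ is the constant of Theorem \ref{main}.

\subsection{Zeros of modular forms}
\begin{corollary}
Let $f\neq0$ be a meromorphic modular form of integral weight on $\Gamma_1(p)$. If $f$ has a zero or pole on $Y(\CC)$, then it has more than $p^c$ zeros and poles there, counted without multiplicity.
\end{corollary}
\begin{proof}
If $f$ has weight $k$, then the divisor of $f^{12}/\Delta^k$ gives a non-trivial relation among these points in $J(\CC)\otimes\Q$.
\end{proof}

\subsection{Uniform Mordell--Lang}
\begin{corollary}
Let $\Lambda\subset J(\CC)$ be a subgroup of finite rank $r$, and let $d\geq1$ satisfy $(r+1)d\leq p^c$. Then at most $\binom{r+d}d-1$ non-zero effective divisors on $Y_{\CC}$ of degree at most $d$ have their class in $\Lambda$. This bound is attained for all such $r$ and $d$.
\end{corollary}
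\begin{proof}
Any $r+1$ of these divisors have dependent classes. By Theorem \ref{main}, they are dependent as divisors. So all of them span a space of dimension at most $r$, and each is determined by its multiplicities at $r$ suitable points. This gives the bound. Equality holds when $\Lambda$ is generated by $r$ distinct points of $Y$.
\end{proof}

For $r=0$, the corollary says that every effective divisor of degree at most $p^c$ on $X$ with torsion class is supported on the cusps. For $d=1$, it solves the Mordell--Lang problem for the division group generated by any $r\leq p^c-1$ points of $Y$: this group meets $X$ only in those points and the cusps.

\subsection{Points of low degree}
\begin{corollary}
Let $K$ be a number field, let $x\in Y(\overline K)$ have degree at most $p^c$ over $K$, and let $F$ be the Galois closure of $K(x)/K$. Then $J(F)\otimes\Q$ contains the permutation representation of $\operatorname{Gal}(F/K)$ on the conjugates of $x$.
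\end{corollary}
\begin{proof}
The conjugates are linearly independent by Theorem \ref{main}.
\end{proof}

So, to exclude new non-cuspidal points over an extension of degree at most $p^c$, it suffices to find one constituent of its permutation representation that does not occur in the Mordell--Weil group.

\begin{thebibliography}{99}
\bibitem{abramovich} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), 1005--1011.
\bibitem{baker} M. Baker, \emph{Torsion points on modular curves}, Invent. Math. \textbf{140} (2000), 487--509.
\bibitem{bilu} Yu. Bilu and P. Parent, \emph{Runge's method and modular curves}, Int. Math. Res. Not. (2011), 1997--2027.
\bibitem{bombieri} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbb G_m$}, Ann. Scuola Norm. Sup. Pisa \textbf{20} (1993), 61--89.
\bibitem{box} J. Box, \emph{Computing models for quotients of modular curves}, arXiv preprint (2021).
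\bibitem{bp} A. Buium and B. Poonen, \emph{Independence of points on elliptic curves arising from special points on modular and Shimura curves, I}, Duke Math. J. \textbf{147} (2009), 181--191.
\bibitem{clt} A. Chambert-Loir and A. Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier \textbf{59} (2009), 977--1014.
\bibitem{dgh} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. \textbf{194} (2021), 237--298.
\bibitem{gr} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014), 343--403.
\bibitem{km} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.
\bibitem{kl} D. Kubert and S. Lang, \emph{Modular units}, Springer, 1981.
\bibitem{kuhne} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.
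\bibitem{laurent} M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. \textbf{66} (1994), 181--199.
\bibitem{mw} D. Masser and G. W\"ustholz, \emph{Estimating isogenies on elliptic curves}, Invent. Math. \textbf{100} (1990), 1--24.
\bibitem{mu} P. Michel and E. Ullmo, \emph{Points de petite hauteur sur les courbes modulaires $X_0(N)$}, Invent. Math. \textbf{131} (1998), 645--674.
\bibitem{mumford} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965), 1007--1016.
\bibitem{pazuki} F. Pazuki, \emph{Modular invariants and isogenies}, Int. J. Number Theory \textbf{15} (2019), 569--584.
\bibitem{selberg} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. \textbf{8} (1965), 1--15.
\bibitem{tamagawa} A. Tamagawa, \emph{Ramification of torsion points on curves with ordinary semistable Jacobian varieties}, Duke Math. J. \textbf{106} (2001), 281--319.
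\bibitem{turcas} G. C. Turcas, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.
\bibitem{vojta} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. \textbf{133} (1991), 509--548.
\bibitem{yyz} J. Yu, X. Yuan and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, preprint.
\bibitem{yuan} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008), 603--649.
\bibitem{yz} X. Yuan and S. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.
\bibitem{zhang} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. \textbf{112} (1993), 171--193.
\end{thebibliography}
\end{document}
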